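\documentclass{amsart}
\usepackage{amsthm,amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{theorem}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}

\begin{document}

\title[The least volume of a surface with a vector field.]{The least volume of a canonically polarized surface with a vector field.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a canonically polarized surface, with at worst rational double points, in characteristic $p$. We prove that $X$ has no nonzero global vector field if $p>5K_X^2+33$, and that neither constant can be lowered. More precisely, for every prime $p$ we determine the least value of $K_X^2$ for which a nonzero vector field occurs. This is the first volume at which the moduli stack of canonically polarized surfaces in characteristic $p$ fails to be Deligne-Mumford.
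\end{abstract}

\maketitle

\section{Introduction}

The purpose of this paper is to decide, in each characteristic, how small $K_X^2$ can be for a canonically polarized surface $X$ which carries a nonzero global vector field.

By a canonically polarized surface we mean a normal projective surface over an algebraically closed field, with at worst rational double points and with ample canonical class. Its automorphism scheme $\mathrm{Aut}(X)$ is finite, and the Lie algebra of $\mathrm{Aut}(X)$ consists of the global vector fields. So nonzero vector fields exist exactly when $\mathrm{Aut}(X)$ is not reduced. This happens only in characteristic $p>0$, and it is what prevents the moduli stack of these surfaces from being Deligne-Mumford.

Tziolas~\cite[Theorem 3.1]{Tz17} showed, without an explicit bound, that $\mathrm{Aut}(X)$ is reduced when $p$ is large compared to $K_X^2$. In~\cite[Theorem 1.1]{Tz20a} he proved that if $X$ has a nonzero vector field and
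\[
p>\max\{8(K_X^2)^3+12(K_X^2)^2+3,\ 4508K_X^2+3\},
\]
then $X$ is unirational and simply connected. He also posed there the problem of finding an explicit inequality which excludes vector fields altogether. In~\cite{Tz20b} he excluded actions of $\mu_p$ under a doubly exponential condition, for instance when $\ln p>9!\,e^{7K_X^2}$. We know of no explicit bound in the literature which excludes all vector fields on all canonically polarized surfaces. In the opposite direction, Schr\"oer and Tziolas~\cite{ST26} have recently constructed such surfaces whose vector fields contain an $\mathfrak{sl}_2$-triple.

Our first result solves the problem.

\begin{theorem}\label{main-1}
Let $X$ be a canonically polarized surface in characteristic $p$. If
\[
p>5K_X^2+33,
\]
then every global vector field on $X$ is zero, and so $\mathrm{Aut}(X)$ is reduced.
\end{theorem}

In particular no surface satisfies the hypotheses of~\cite[Theorems 1.1, 1.2]{Tz20a}. The second result gives the exact threshold for every prime. For $p\geq 7$ define $\gamma(p)$ by the table
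\[
\begin{array}{l|cccc}
p \bmod 5 & 1&2&3&4\\ \hline
p\equiv 1,19 \pmod{24} & 21&27&23&29\\
p\equiv 5,23 \pmod{24} & 31&22&23&19\\
p\equiv 7,11,13,17 \pmod{24} & 31&27&23&29
\end{array}
\]
and for any prime $p$ put
\[
v(p)=\begin{cases}
1 & \text{if } p\leq 23 \text{ or } p=31,\\
2 & \text{if } p=43,\\
8 & \text{if } p=73,\\
(p-\gamma(p))/5 & \text{otherwise.}
\end{cases}
\]

\begin{theorem}\label{main-2}
Let $k$ be an algebraically closed field of characteristic $p>0$.
\begin{enumerate}
\item If a canonically polarized surface $X$ over $k$ has a nonzero global vector field, then $K_X^2\geq v(p)$.
\item There is a canonically polarized surface $X$ over $k$ with $K_X^2=v(p)$ and $\mu_p\subset\mathrm{Aut}(X)$.
\end{enumerate}
\end{theorem}

Thus a nonzero vector field forces $p\leq 5K_X^2+31$ unless $(p,K_X^2)$ is $(43,2)$ or $(73,8)$. Both of these pairs occur, and they satisfy $p=5K_X^2+33$. The equality $p=5K_X^2+31$ occurs for infinitely many primes, for example for all $p\equiv 11\pmod{30}$ with $p>11$. Hence both constants in Theorem~\ref{main-1} are optimal, even for actions of $\mu_p$. We do not claim that every integer larger than $v(p)$ occurs as $K_X^2$.

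The consequences for moduli are the following.

\begin{corollary}
Let $\mathcal{M}_a$ be the moduli stack of canonically polarized surfaces with $K^2=a$ over a field of characteristic $p>0$. If $a<v(p)$, then $\mathcal{M}_a$ is Deligne-Mumford, and $Def(X)$ is pro-representable for each of its geometric points $X$. The stack $\mathcal{M}_{v(p)}$ is not Deligne-Mumford.
\end{corollary}

Indeed, an Artin stack is Deligne-Mumford if and only if its stabilizers are unramified, and a projective variety without vector fields has a pro-representable deformation functor~\cite[Corollary 2.6.4]{Se06}. Unlike~\cite[Theorems 1.3, 1.4]{Tz20a}, the corollary needs no hypothesis on the fundamental group.

The constant $5$ is explained by the next theorem, which applies in a wider range.

\begin{theorem}\label{main-3}
Let $X$ be a canonically polarized surface in characteristic $p$ with a nonzero global vector field, and let $S$ be its minimal resolution. Suppose that $p>6K_X^2+3$, or that $p_g(S)\geq 2$ and $p>2K_X^2+3$. Then $X$ has a singular point of type $A_{rp-1}$ for some $r\geq 1$. In particular $p\leq b_2(S)$.
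\end{theorem}

Noether's inequality gives $b_2(S)\leq 5K_X^2+34$, and this leads to Theorem~\ref{main-1}.

Here is an outline of the proofs. A vector field on $S$ preserves a canonical or bicanonical pencil, although it may move the members. For large $p$ the resulting fibration is generically smooth, and its singular fibers lie over the zeros of a vector field on the base. So there are at most two of them, which contradicts a theorem of Szpiro. Therefore a vector field on $X$ cannot lift to $S$, and by results of Wahl and Hirokado the obstruction is a point of type $A_{rp-1}$. Near the threshold, this point forces $S$ to lie on one of the two Noether lines. Apart from two small cases, $S$ is then birationally a double cover of a Hirzebruch surface, and an area estimate shows that the equation of the branch curve has only three monomials. The numbers $\gamma(p)$ come from computing the invariants of these covers.

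Three ingredients are taken from~\cite{Tz20a}: counting exceptional curves in order to lift a vector field, finding fixed points from stable ideals of small colength, and applying Tate's theorem to a pluricanonical pencil. The pencils used there consist of stable curves, and dropping this requirement is what makes a pencil always available. Our study of the canonical map follows Horikawa~\cite{Ho76} and Liedtke~\cite{Li08,Li13}. The examples are Delsarte surfaces in the sense of Shioda~\cite{Sh86}. Over $\mathbb{C}$ there are parallel results on finite automorphism groups. Chen~\cite{Ch94} bounds cyclic groups acting on genus two fibrations. Wen~\cite{We21} shows that a prime dividing $|\mathrm{Aut}(X)|$ is at most $31$ and different from $29$ when $K_X^2=1$ and $p_g=2$. Our equations for $p=11$ and $p=31$ appear in his paper, and the lattice computation in Proposition~\ref{case-1} is of the same kind as his.

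The sections are arranged as follows. Section~\ref{sec-not} fixes notation and states the results we quote. Section~\ref{sec-pencil} treats stable pencils, and Section~\ref{sec-sing} proves Theorems~\ref{main-1} and~\ref{main-3}. Section~\ref{sec-ex} constructs the examples. Sections~\ref{sec-method},~\ref{sec-small} and~\ref{sec-large} prove the lower bound in Theorem~\ref{main-2}.

\section{Notation and known results.}\label{sec-not}

We work over an algebraically closed field $k$ of characteristic $p>0$. A vector field $D$ on a variety is a $k$-derivation of its structure sheaf. An ideal $I$ is \emph{stable} if $D(I)\subset I$, and a point is \emph{fixed} if its ideal is stable. A vector field lifts to the blow up of a stable ideal, because it acts on the Rees algebra.

A projective variety with a nonzero vector field has a nonzero one with $D^p=0$ or $D^p=D$, and those with $D^p=D$ correspond to actions of $\mu_p$. If a vector field of one of these two kinds has no fixed point on a smooth surface $S$, then the quotient $\pi\colon S\to Y$ has degree $p$, $Y$ is smooth and $K_S=\pi^*K_Y$~\cite{RS76}.

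Let $W$ be a projective surface with at worst rational double points. A vector field $D$ on $W$ acts on the sheaves $\OO_W(mK_W)$ by the Lie derivative, and hence acts as a graded derivation of the canonical ring. So if $W$ is of general type, $D$ is regular on its canonical model. By the Leibniz rule, the base ideal of a $D$-invariant subspace of $H^0(mK_W)$ is stable.

A \emph{fibration} is a morphism $f\colon W\to C$ from a normal projective surface to a smooth projective curve with $f_*\OO_W=\OO_C$. Its generic fiber is regular and geometrically integral~\cite[Chapter 7]{Ba01}, and its \emph{genus} is the arithmetic genus of that fiber. A fiber is called singular if it is not a smooth scheme. A vector field $D$ on $W$ induces a vector field $D_C$ on $C$. The map $f$ is smooth at each smooth point of $W$ whose image is not a zero of $D_C$, since $df(D)\neq0$ there.

\begin{theorem}\label{known}
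The following statements hold.
\begin{enumerate}
\item Let $S$ be a smooth minimal surface of general type. Then $K_S^2\geq 2p_g-4$~\cite[Theorem 2.1]{Li08}. If the canonical map is birational onto its image, then $K_S^2\geq 3p_g-7$~\cite{Li13}. If $p\neq 2$, then $\chi(\OO_S)\geq1$~\cite{Gu16}.
\item The generic fiber of a fibration of genus $g$ is smooth if $p>2g+1$~\cite{Ta52,Sc09}.
\item A semistable fibration over $\PP^1$ whose generic fiber is smooth of genus at least two, and which is not isotrivial, has at least three singular fibers~\cite{Sz81}. (In fact it has at least four~\cite{Ng98}.)
\item Let $p\geq 7$, and consider a rational double point which is not of type $A_{rp-1}$ for any $r\geq 1$. Every vector field defined near it lifts to the minimal resolution~\cite{Wa75},~\cite[Theorem 1.1]{Hi19}; see also~\cite[Proposition 5.3]{MS22}.
\end{enumerate}
\end{theorem}

We also use the standard theory of double covers $y^2=\Phi$ of a smooth surface, for $p\neq2$ and $\Phi$ reduced. The cover has at worst a rational double point over a point where $\Phi$ has multiplicity at most two, or has multiplicity three and at least two distinct tangents, or is $s^3+x^5$ plus terms of higher weight in local coordinates $s,x$.

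The \emph{area} of a plane polygon always means twice its Euclidean area. For a lattice triangle it is the absolute value of the determinant of two edge vectors.

\section{Pencils preserved by a vector field.}\label{sec-pencil}

The aim of this section is Proposition~\ref{smooth}, which excludes vector fields on the minimal resolution. The argument for the first part of the next lemma comes from~\cite[Section 4]{Tz20a}.

\begin{lemma}\label{ideal}
Let $D$ be a vector field on a smooth surface.
\begin{enumerate}
\item If $J$ is a stable ideal of finite colength less than $p$, then every point of $V(J)$ is fixed.
\item If $I=\OO(-Z)J$ is stable, where $Z$ is an effective divisor and $J$ has finite colength, then $J$ is stable.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $P\in V(J)$ is not fixed, and choose $u\in\mathfrak m_P$ such that $Du$ is a unit. The least $r$ with $u^r\in J_P$ satisfies $1\leq r<p$. Then $ru^{r-1}Du\in J_P$ gives $u^{r-1}\in J_P$, a contradiction.

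For (2), let $z$ be a local equation of $Z$. The function $Dz/z$ is regular outside a finite set, hence regular. For $h\in J$ we get $Dh=D(zh)/z-hDz/z\in J$.
\end{proof}

The next lemma is a standard consequence of Szpiro's theorem; compare~\cite{Be81}.

\begin{lemma}\label{three}
Let $f\colon S\to\PP^1$ be a fibration of genus $g\geq2$ on a smooth surface of general type. If $p>2g+1$, then $f$ has at least three singular fibers.
\end{lemma}

\begin{proof}
Suppose that $f$ is smooth over $\PP^1\setminus\{0,\infty\}$. Choose a prime $l\geq3$ which is a primitive root modulo $p$. Since $2g<p-1$, the order $N$ of $\mathrm{GL}_{2g}(\FF_l)$ is prime to $p$. After the base change $t=u^N$, the inertia groups at $0$ and $\infty$ therefore act trivially on the $l$-torsion of the Jacobian of the generic fiber. By~\cite[Expos\'e IX, 4.7]{SGA7} and~\cite[Theorem 2.4]{DM69}, the relatively minimal model $f'\colon S'\to \PP^1$ of the new fibration is semistable. It has at most two singular fibers, so it is isotrivial by Theorem~\ref{known}(3).

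All fibers of its stable model are then isomorphic to one smooth curve $F$. The scheme of isomorphisms with $F$ is finite, unramified and surjective over $\PP^1$, so it has a section. Thus $S'$ is birational to $F\times\PP^1$. This is impossible, because $S'$ dominates $S$ separably and $S$ is of general type.
\end{proof}

\begin{proposition}\label{smooth}
Let $S$ be a smooth minimal surface of general type, and let $m\geq1$ satisfy $h^0(mK_S)\geq2$. If $p>m(m+1)K_S^2+3$, then $S$ has no nonzero vector field.
\end{proposition}

\begin{proof}
Suppose that $D\neq0$ is a vector field with $D^p=0$ or $D^p=D$. Triangularizing its action on $H^0(mK_S)$ gives an invariant subspace of dimension two. Let $M$ be the moving part of this pencil. Since $K_S$ and $M$ are nef,
\[
K_S\cdot M\leq mK_S^2,\qquad M^2\leq mK_S\cdot M\leq m^2K_S^2<p.
\]
The base ideal of the moving part has colength $M^2$. By Lemma~\ref{ideal} it is stable and the base points are fixed. So $D$ lifts to the blow up of a base point, and the pullback of the ideal is again stable. If the point has multiplicity $r$, the blow up lowers $M^2$ by $r^2$ and raises $K\cdot M$ by $r$. Hence the argument can be repeated. We reach a smooth surface $S'$ to which $D$ lifts, and on which the moving part $M'$ is free and satisfies
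\[
K_{S'}\cdot M'\leq K_S\cdot M+M^2\leq m(m+1)K_S^2.
\]
Let $f\colon S'\to C$ be the Stein factorization of the map defined by the pencil, and let $g$ be its genus. Since $K_{S'}$ is big and $M'$ is a sum of fibers, $0<2g-2\leq K_{S'}\cdot M'$. Therefore $p>2g+1$, and the generic fiber is a smooth curve of genus at least two. Such a curve has no nonzero vector field, so $D_C\neq0$. Hence $C$ has genus zero or one.

\textbf{Case 1: $C=\PP^1$.} Then $D_C$ has at most two zeros, so $f$ has at most two singular fibers. This contradicts Lemma~\ref{three}.

\textbf{Case 2: $C$ is elliptic.} Then $S'=S$, since otherwise the last exceptional curve would dominate $C$. The field $D_C$ has no zeros, so $D$ has no fixed points. The quotient $Y$ is smooth and $K_S^2=pK_Y^2$. This contradicts $0<K_S^2<p$.
\end{proof}

\section{Singularities at which a vector field does not lift.}\label{sec-sing}

In this section we prove Theorems~\ref{main-1} and~\ref{main-3}. Let $X$ be a canonically polarized surface and $S$ its minimal resolution. Then $S$ is minimal of general type and $K_S^2=K_X^2$. Put
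\[
j=K_X^2-2p_g(S)+4 .
\]
We have $j\equiv K_X^2\pmod2$, and $j\geq0$ by Noether's inequality.

\begin{lemma}\label{betti}
$b_2(S)\leq 10+12p_g-8h^1(\OO_S)-K_X^2=5K_X^2+34-6j-8h^1(\OO_S)$.
\end{lemma}

\begin{proof}
Combine Noether's formula $2-2b_1+b_2=12(1-h^1(\OO_S)+p_g)-K_S^2$ with $b_1=2\dim\mathrm{Pic}^0(S)\leq2h^1(\OO_S)$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{main-3}}]
In both cases $p\geq7$. By Riemann-Roch, $h^0(2K_S)\geq K_S^2+\chi(\OO_S)\geq2$. So Proposition~\ref{smooth} applies with $m=2$ in the first case and with $m=1$ in the second, and the vector field does not lift to $S$. By Theorem~\ref{known}(4), $X$ has a point of type $A_{rp-1}$. The $rp-1$ curves over it, together with $K_S$, are numerically independent. Hence $rp\leq b_2(S)$.
\end{proof}

\begin{proposition}\label{near}
Suppose that $X$ has a nonzero vector field and that $p\geq5K_X^2+24$. Then
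\begin{equation}\label{eq-near}
p\leq b_2(S)\leq 5K_X^2+34-6j-8h^1(\OO_S),
\end{equation}
and $j\leq1$. Moreover $X$ has a point $Q$ of type $A_{p-1}$, and no other point of $X$ is of type $A_{rp-1}$ for any $r$.
\end{proposition}

\begin{proof}
Theorem~\ref{main-3} applies if $p_g\geq2$. If $p_g\leq1$, then Lemma~\ref{betti} and $b_2\geq1$ give $K_X^2\leq21$. Hence $6K_X^2+3\leq5K_X^2+24\leq p$. As $6K_X^2+3$ is not prime, we have $p>6K_X^2+3$, and the theorem applies again. This proves (\ref{eq-near}), and $j\leq1$ follows. Finally $b_2(S)\leq p+10<2p-1$, so $S\to X$ contracts fewer than $2p-2$ curves. This gives the last assertion.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{main-1}}]
If there were a nonzero vector field, then (\ref{eq-near}) would give $p=5K_X^2+34$ and $j=0$. But then $K_X^2$ is even, and so is $p$, which is absurd.
\end{proof}

\section{Double covers defined by trinomials.}\label{sec-ex}

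This section proves Theorem~\ref{main-2}(2). The main computation, Proposition~\ref{compute}, is also used for the lower bound. A vector field $\tau t\partial_t+\xi x\partial_x$ with $\tau,\xi\in\FF_p$ is called \emph{diagonal}.

\begin{lemma}\label{torus}
Let $p\neq2$. Let $\Phi(t,x)$ be a sum of three monomials whose exponents span a triangle of area $\delta$, where $p\mid\delta$ and $p^2\nmid\delta$.
\begin{enumerate}
\item In the torus $tx\neq0$, the curve $\Phi=0$ is reduced and has multiplicity at most two at every point.
\item There are a nonzero diagonal vector field $D$ and $\lambda\in\FF_p$ with $D\Phi=\lambda\Phi$. Setting $Dy=\lambda y/2$ extends $D$ to the surface $y^2=\Phi$, and $D^p=D$.
\end{enumerate}
\end{lemma}

\begin{proof}
Up to a monomial factor, $\Phi=1+u_1+u_2$ with monomials $u_1,u_2$. Their exponent matrix has determinant $\pm\delta$, so it has rank one modulo $p$. A nonzero vector of its kernel gives (2).

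There is also a diagonal field $\theta$ with $\theta u_i=\lambda_iu_i$ and $(\lambda_1,\lambda_2)\neq(0,0)$. A singular point of the curve satisfies $1+u_1+u_2=\lambda_1u_1+\lambda_2u_2=0$. These equations force $\lambda_1,\lambda_2$ to be nonzero and distinct, and they determine $u_1,u_2$. As $\delta\neq0$, the singular points are finite in number. At each of them $\theta^2(1+u_1+u_2)=\lambda_1(\lambda_1-\lambda_2)u_1\neq0$, so the multiplicity is two.
\end{proof}

\begin{proposition}\label{compute}
Let $p\geq29$. For $d\in\{5,6\}$ and integers $a,b,c$ with $db-(d-1)a-c=p$, let $T\to\PP^1$ be the smooth relatively minimal model of the genus two curve
\begin{equation}\label{eq-tri}
y^2=t^a+t^bx+t^cx^d
\end{equation}
over $k(t)$. The least value of $K_T^2$, over all such $d,a,b,c$, is $(p-\gamma(p))/5$. Whenever $K_T^2>0$, the surface $T$ is minimal of general type, and its canonical model has a nontrivial action of $\mu_p$.
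\end{proposition}

\begin{proof}
\textbf{Step 1: A projective model.} For fixed $d$, two admissible triples $(a,b,c)$ differ by an integral combination of $(1,1,1)$ and $(0,1,d)$. Multiplying $y$ and $x$ by powers of $t$ changes the triple by an arbitrary integral combination of $(2,2,2)$ and $(0,1,d)$. So $T$ depends only on $d$ and on the parity of $a$.

Let $(a',b',c')$ satisfy $db'-(d-1)a'-c'=-p$ and $a'\equiv a\pmod2$. Then
\[
(a+a',\,b+b',\,c+c')=(2q,\,2q+r,\,2q+dr)
\]
for some integers $q,r$. In the coordinates $u=1/t$, $x'=t^rx$, $y'=t^{-q}y$, the equation (\ref{eq-tri}) reads $y'^2=u^{a'}+u^{b'}x'+u^{c'}x'^d$.

Suppose that the six exponents are nonnegative. The two right hand sides, regarded as binary sextics, then define a divisor $B$ on the Hirzebruch surface $\FF$ obtained by this gluing. Let $\ell$ be a fiber and $\sigma$ the section $x=\infty$. We have $\sigma^2=r$, $K_\FF\sim-2\sigma+(r-2)\ell$ and $B\sim6\sigma+2q\ell$. Let $W\to\FF$ be the double cover branched along $B$. Its canonical class is the pullback of $L=\sigma+(q+r-2)\ell$. Putting $N=2q+3r$, we get
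\begin{equation}\label{eq-W}
K_W^2=2N-8,\qquad\chi(\OO_W)=N-1.
\end{equation}
If $d=5$, then $10N=5(b+b')+5(c+c')$. If $d=6$, then $10N=6(b+b')+4(c+c')$. Eliminating $b$ gives
\begin{equation}\label{eq-N}
10N=\begin{cases}p+(4a+6c)+5(b'+c')&\text{if }d=5,\\ p+(4c'+6b')+5(a+c)&\text{if }d=6.\end{cases}
\end{equation}

\textbf{Step 2: The choice of exponents.} Let $(\alpha,\beta)$ be one of the two pairs listed under the class of $p$ in the following table. In every case $\alpha-\beta\equiv p\pmod5$. The last row is used in Step 4.
\[
\begin{array}{c|cc|cc|cc|cc}
p\bmod5&\multicolumn{2}{c|}{1}&\multicolumn{2}{c|}{2}&\multicolumn{2}{c|}{3}&\multicolumn{2}{c}{4}\\ \hline
(\alpha,\beta)&(1,0)&(2,1)&(2,0)&(3,1)&(3,0)&(0,2)&(0,1)&(1,2)\\
\kappa(\alpha,\beta)&31&21&27&22&23&23&29&19
\end{array}
\]
For $d=5$, take $(a,c)=(\alpha,\beta)$. Take $(b',c')=(\epsilon,1+\epsilon)$ if $p\equiv1\pmod4$, and $(b',c')=(1+\epsilon,\epsilon)$ if $p\equiv3\pmod4$. Then $b$ is an integer, and $a'$ is $(p-1)/4+\epsilon$ or $(p+5)/4+\epsilon$ respectively.

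For $d=6$, take $(c',b')=(\alpha,\beta)$. Take $(a,c)=(1+\epsilon,\epsilon)$ if $p\equiv1\pmod3$, and $(a,c)=(\epsilon,1+\epsilon)$ if $p\equiv2\pmod3$. Then $b$ is an integer, and $a'=(p+6\beta-\alpha)/5$ is an integer congruent to $\alpha+1$ modulo $2$.

In both cases $\epsilon\in\{0,1\}$ is determined by the condition $a\equiv a'\pmod2$. In terms of Legendre symbols,
\begin{equation}\label{eq-eps}
\epsilon=0\iff(-1)^\alpha=\begin{cases}\left(\frac{-2}{p}\right)&\text{if }d=5,\\[2pt] \left(\frac{-3}{p}\right)&\text{if }d=6.\end{cases}
\end{equation}
For each $d$, the two pairs $(\alpha,\beta)$ give the two parities of $a$. So these choices account for all the surfaces $T$. Since $p\geq 29$ we have $b,a'\geq5$. From (\ref{eq-W}) and (\ref{eq-N}),
\begin{equation}\label{eq-KW}
p-5K_W^2=35-4\alpha-6\beta-10\epsilon.
\end{equation}

\textbf{Step 3: The singularities.} Over $t\neq0,\infty$, the curve $B$ misses $x=0$ and is smooth at its points with $x=\infty$. By Lemma~\ref{torus}, $W$ has only rational double points there.

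Let $s$ be $t$ or $u$. Modulo $s^5$, and up to interchanging the homogeneous fiber coordinates $x,z$, the equation of $B$ is one of
\[
z(s^\alpha z^5+s^\beta x^5),\qquad s^\epsilon(x^6+sz^6),\qquad s^\epsilon xz(x^4+sz^4).
\]
The fiber $s=0$ has multiplicity at most one in $B$, so $B$ is reduced. Its singular points on this fiber satisfy $xz=0$. At each of them the initial form has degree two, or is $s^2x$ or $s^2z$, except at the point $x=0$ of the first equation when $\alpha=3$. For $(\alpha,\beta)=(3,0)$ the local equation there is $s^3+x^5$ plus terms of higher weight. So if $(\alpha,\beta)\neq(3,1)$, then $W$ has only rational double points. As $K_W$ is ample over $\PP^1$, the minimal resolution of $W$ is $T$, and $K_T^2=K_W^2$.

Suppose that $(\alpha,\beta)=(3,1)$. The local equation is $s(s^2+x^5)$ modulo $s^5$. We blow up twice, by $s=xs_1$ and $s_1=xs_2$, and normalize the cover. The branch curve becomes first $xs_1(s_1^2+x^3+\cdots)$ and then $s_2(s_2^2+x+\cdots)$. The resulting surface $W'$ has only rational double points. The two centers have multiplicities $3$ and $4$, so $K_{W'}^2=K_W^2-2$ and $\chi(\OO_{W'})=N-2$.

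The blown up fiber consists of the strict transform $\ell_0$ of $s=0$ and the exceptional curves $E_1,E_2$. Here $E_1^2=-2$ and $E_2^2=-1$, and $\ell_0$ and $E_1$ are disjoint and each meets $E_2$ once. The class $K_{W'}$ is the pullback of $L-E_2$. The curve $E_1$ is a connected component of the branch curve, so it is covered by a $(-1)$-curve in the smooth locus of $W'$. Contract this curve. The new canonical class, pulled back to $W'$, is the pullback of $L-E_2-\frac12E_1$, which has degrees $0,0,\frac12$ on $\ell_0,E_1,E_2$. So it is nef over $\PP^1$, and resolving the rational double points gives $T$. Hence $K_T^2=K_W^2-1$ in this case.

\textbf{Step 4: The least value.} By (\ref{eq-KW}) and Step 3,
\[
p-5K_T^2=\kappa(\alpha,\beta)-10\epsilon
\]
in all cases. If $p\equiv1,19\pmod{24}$, both symbols in (\ref{eq-eps}) equal $1$, so $\epsilon=0$ exactly when $\alpha$ is even. If $p\equiv5,23\pmod{24}$, both equal $-1$, so $\epsilon=0$ exactly when $\alpha$ is odd. For the other primes the symbols differ, and each pair has $\epsilon=0$ for one value of $d$. Reading the table, we find that the largest value of $p-5K_T^2$ is $\gamma(p)$.

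\textbf{Step 5: Minimality and the action.} Suppose that $K_T^2>0$. Then $N\geq5$ and $\chi(\OO_T)\geq3$, so $p_g(T)>0$. The minimal model $T_0$ has $K_{T_0}^2\geq K_T^2>0$, so it is of general type. If $T\neq T_0$, then $K_{T_0}^2\geq2$ and $T$ contains a $(-1)$-curve, which is necessarily horizontal. The image $F_0\subset T_0$ of a general fiber then has $F_0^2\geq1$ and $0\leq K_{T_0}\cdot F_0\leq1$. This contradicts the Hodge index theorem. So $T$ is minimal.

The diagonal field $D$ of Lemma~\ref{torus} is regular on the toric surface $\FF$, and on its toric blow up used in Step 3. In every toric chart the branch curve is defined by a monomial multiple of the trinomial, which is an eigenvector of $D$. So $D$ is regular on $W$, and on $W'$ when $(\alpha,\beta)=(3,1)$. By Section~\ref{sec-not} it is regular on the canonical model, and $D^p=D$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{main-2}(2)}]
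Proposition~\ref{compute} settles all primes $p\geq29$ other than $31$, $43$ and $73$.

\textbf{Case 1: $p=43$ or $p=73$.} Let $m=8$ or $m=10$ respectively, and let $X$ be the double plane
\[
w^2=x^{m-1}y+y^{m-1}z+z^{m-1}x.
\]
The triangle of exponents has area $m^2-3m+3=p$. The branch curve meets $xyz=0$ only at the coordinate points, where it is smooth. By Lemma~\ref{torus}, $X$ has only rational double points and carries a nontrivial action of $\mu_p$. Its canonical class is the pullback of $\OO(m/2-3)$, so it is ample, with $K_X^2=2$ or $8$.

\textbf{Case 2: $3\leq p\leq23$ or $p=31$.} Let $X\subset\PP(1,1,2,5)$ be the hypersurface $w^2=z^5+G(x,y,z)$ of degree ten, with $G$ as in the table below. The table also gives the area $\delta$, and the leading terms of $z^5+G$ at two points of $\PP(1,1,2)$.
\[
\begin{array}{c|l|c|c|c}
p&G&\delta&(0:1:0)&(1:0:0)\\ \hline
3&y^{10}+x^6y^2z&30&1&y^2z\\
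5&xy^9+x^9y&40&x&y\\
7&y^{10}+x^7yz&35&1&yz\\
11&x^2y^8+x^6y^2z&22&x^2&y^2z\\
13&xy^9+x^6y^2z&26&x&y^2z\\
17&xy^7z+x^5yz^2&17&xz&yz^2\\
19&x^2y^8+x^5yz^2&19&x^2&yz^2\\
23&x^3y^7+x^7yz&23&x^3+z^5&yz\\
31&xy^9+x^7yz&31&x&yz
\end{array}
\]
The surface $X$ avoids the singular points of $\PP(1,1,2,5)$, and it is smooth where $x=y=0$. Away from the two listed points, the curve $z^5+G=0$ is smooth along $xyz=0$. By the table and Lemma~\ref{torus}, $X$ has only rational double points. By adjunction $\omega_X=\OO_X(1)$, so $K_X$ is ample and $K_X^2=1$. The field given by Lemma~\ref{torus} in the chart $y=1$ comes from a graded derivation which preserves the ideal of $X$. Hence $\mu_p\subset\mathrm{Aut}(X)$.

\textbf{Case 3: $p=2$.} Take $w^2=\Psi$ in $\PP(1,1,2,5)$, with $\Psi=z^5+xy^9+x^7yz$. This surface is again smooth where $x=y=0$. At a singular point in the chart $y=1$ we have $\Psi_x=1+x^6z=0$, so $\Psi_{xz}=x^6\neq0$ and the point is of type $A_1$. The only singular point with $y=0$ is $(1:0:0:0)$, also of type $A_1$. As before $K_X$ is ample and $K_X^2=1$. The field $w\partial_w$ defines a nontrivial action of $\mu_2$.
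\end{proof}

\section{Strategy of the proof of the lower bound.}\label{sec-method}

For the rest of the paper, suppose that $X$ is a counterexample to Theorem~\ref{main-2}(1). Thus $K_X^2<v(p)$, and $X$ has a vector field $D\neq0$ with $D^p=0$ or $D^p=D$. We keep the notation $S$ and $j$ of Section~\ref{sec-sing}.

Since $v(p)>1$, we have $5v(p)\leq p-19$, and therefore $p\geq5K_X^2+24$. So Proposition~\ref{near} applies. Let $Q\in X$ be the point of type $A_{p-1}$, and let $\Gamma=\Gamma_1+\dots+\Gamma_{p-1}\subset S$ be the chain over it.

\begin{lemma}\label{cases}
One of the following holds: $K_X^2=1$ and $p=29$; $K_X^2=5$ and $p=53$; $K_X^2=4$ and $p\in\{47,53\}$; or $K_X^2\geq10$.
\end{lemma}

\begin{proof}
By (\ref{eq-near}), $p\leq5K_X^2+34$ if $K_X^2$ is even, and $p\leq5K_X^2+28$ if it is odd. For $K_X^2=1,\dots,9$ these bounds are $33,44,43,54,53,64,63,74,73$. It remains to compare them with the list of the primes $p\leq74$ with $v(p)>1$:
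\[
\begin{array}{c|ccccccccccc}
p&29&37&41&43&47&53&59&61&67&71&73\\ \hline
v(p)&2&2&2&2&5&6&6&6&8&8&8
\end{array}
\]
Only the stated pairs remain.
\end{proof}

The pair $K_X^2=5$, $p=53$ will be excluded by a discriminant. In the other cases we construct a genus two fibration, deduce that $D$ comes from an action of $\mu_p$, and show that $S$ is defined by a trinomial. The next two lemmas carry out the common steps.

\begin{lemma}\label{mult}
Suppose that the base scheme of $|K_S|$ is empty or a reduced point, and let $\tilde S\to S$ be its blow up. Suppose that $f\colon\tilde S\to\PP^1$ is a fibration of genus two which maps $\Gamma$ to a point. Let $\tilde S\to\tilde X$ be the contraction of $\Gamma$. Then $D$ is regular on $\tilde X$ and $D^p=D$. Moreover $Dt=\tau t$, with $\tau\in\FF_p^*$, for a suitable coordinate $t$ on $\PP^1$.
\end{lemma}

\begin{proof}
A $(-2)$-curve through a base point of $|K_S|$ would be a fixed component. So the base point, if there is one, is a smooth point of $X$. It is fixed, since the base ideal is stable. Together with Theorem~\ref{known}(4) and Proposition~\ref{near}, this shows that $D$ lifts to $\tilde X$.

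The map $f$ factors through $\tilde X$, and its generic fiber is smooth of genus two. Hence $D$ induces a nonzero vector field on $\PP^1$. Every singular fiber of $f$ either contains $\Gamma$ or lies over a zero of this field. By Lemma~\ref{three} the field has two distinct zeros, so it is $\tau t\partial_t$ for some coordinate $t$ and some $\tau\neq0$. Then $D^pt=\tau^pt\neq0$. Therefore $D^p=D$ and $\tau\in\FF_p^*$.
\end{proof}

\begin{lemma}\label{trinomial}
Suppose that $k(S)=k(t,x)(\sqrt\Phi)$, where $\Phi\in k[t,x]$ is an eigenvector of a nonzero diagonal vector field. If the Newton polygon of $\Phi$ has area less than $2p$, then $\Phi$ has exactly three terms, and their exponents span a triangle of area $p$.
\end{lemma}

\begin{proof}
The exponents of $\Phi$ lie in one coset of a sublattice of index $p$ in $\ZZ^2$. If they were collinear, a monomial change of coordinates would put $\Phi$ in the form $u_1^r\psi(u_2)$. Then $S$ would be birationally ruled, whatever the parity of $r$. So they are not collinear. Triangulate the Newton polygon using all the exponents as vertices. The area of each triangle is a positive multiple of $p$. Hence there is only one triangle, and it has area $p$.
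\end{proof}

\section{The volume is $1$ or $5$.}\label{sec-small}

\begin{proposition}\label{case-5}
The case $K_X^2=5$, $p=53$ does not occur.
\end{proposition}

\begin{proof}
Here $j=1$, and (\ref{eq-near}) gives $b_2(S)=53$. By Poincar\'e duality, $H^2_{et}(S,\ZZ_5(1))$ modulo torsion is a unimodular $\ZZ_5$-lattice of rank $53$. The classes $K_S,\Gamma_1,\dots,\Gamma_{52}$ span a sublattice of finite index, so their Gram determinant has even $5$-adic valuation. But this determinant is $5\cdot53$.
\end{proof}

\begin{proposition}\label{case-1}
The case $K_X^2=1$, $p=29$ does not occur.
\end{proposition}

\begin{proof}
Here $j=1$ and $p_g=2$, and $h^1(\OO_S)=0$ by (\ref{eq-near}). We first recover the usual equation of such a surface. The moving part $M$ of $|K_S|$ has $K_S\cdot M=1$. So $M^2$ is odd, hence positive, and the Hodge index theorem gives $M\equiv K_S$. Thus $|K_S|$ has no fixed part, and its base scheme is a reduced point $P$. Blowing up $P$ gives a fibration of genus two with a section, and it contracts $\Gamma$. By Lemma~\ref{mult}, $D^p=D$ and $D$ acts nontrivially on the base of the pencil.

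A general $C\in|K_S|$ is a smooth curve of genus two, with $K_S|_C\sim P$ and $K_C\sim2P$. For $m\geq2$, Riemann-Roch and successive restriction to $C$ give
\[
3+\binom m2\leq h^0(mK_S)\leq\sum_{i=0}^mh^0(C,iP)=3+\binom m2 .
\]
So the quotient of the canonical ring $R$ by the equation of $C$ is $\bigoplus_iH^0(C,iP)$. As $P$ is a Weierstrass point, this ring has generators of degrees $1,2,5$ and one relation, of degree ten. Therefore $R$ has generators $x_0,x_1,z,w$ of degrees $1,1,2,5$ and one relation of degree ten, in which $w^2$ and $z^5$ both occur.

Since $\mu_p$ acts on $R$, the generators can be chosen to be eigenvectors. The relation is then an eigenvector too, and completing the square in $w$ preserves these properties. Put $t=x_0/x_1$ and $x=z/x_1^2$. We obtain $k(S)=k(t,x)(\sqrt\Phi)$, where $\Phi$ contains $x^5$ and is an eigenvector of a nonzero diagonal field. Its exponents lie in the triangle with vertices $(0,0),(10,0),(0,5)$, which has area $50<2p$.

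By Lemma~\ref{trinomial} the exponents are $(0,5)$, $(i_1,5-r_1)$ and $(i_2,5-r_2)$, where $1\leq r_\nu\leq5$, $0\leq i_\nu\leq2r_\nu$ and, after reordering, $r_1i_2-r_2i_1=29$. Then $r_1$ and $r_2$ are coprime, and
\[
2r_1r_2-29=r_1(2r_2-i_2)+r_2i_1\geq0 .
\]
So $\{r_1,r_2\}$ is $\{4,5\}$ or $\{3,5\}$. But $11$ is not a nonnegative integral combination of $4$ and $5$, and $1$ is not one of $3$ and $5$.
\end{proof}

\section{The volume is $4$ or at least $10$.}\label{sec-large}

\begin{proposition}\label{case-large}
The cases $K_X^2=4$ and $K_X^2\geq10$ do not occur.
\end{proposition}

\begin{proof}
Put $n=p_g-2$, so that $K_S^2=2n+j$ with $j\in\{0,1\}$. Either $(n,j)=(2,0)$ or $n\geq5$. Put $N=n+4+2j$. We first check that
\begin{equation}\label{eq-big}
p>\tfrac{15}{2}N.
\end{equation}
For $n=2$ this says $p>45$, which holds by Lemma~\ref{cases}. For $n\geq5$ it follows from $p\geq10n+5j+24$, unless $(n,j)$ is $(5,1)$ or $(6,1)$. In the first case $K_X^2=11$ and $p\geq79$, and $v(79)=10$ forces $p\geq83$. In the second, $K_X^2=13$ and $p\geq89$, and $v(89)=12$ forces $p\geq97$. So (\ref{eq-big}) holds in these cases too.

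\textbf{Claim 1:} The canonical map has degree two onto a surface $\Sigma\subset\PP^{n+1}$ of degree $n$. The base scheme of $|K_S|$ is empty if $j=0$, and is a reduced point if $j=1$.

Write $|K_S|=|M|+Z$, with $Z$ the fixed part. Suppose that the canonical image is a curve. Then $M\equiv rC$ for a nef curve $C$ and some $r\geq n+1$. If $K_S\cdot C=1$, then $C^2$ is odd, and the Hodge index theorem gives $K_S^2=1$. So $K_S\cdot C\geq2$ and $K_S^2\geq2n+2$, which is false.

Hence the image is a surface $\Sigma$, and $\deg\Sigma\geq n$. The map is not birational, by Theorem~\ref{known}(1), because $2n+j<3n-1$. Its degree times $\deg\Sigma$ is at most $M^2\leq2n+1$. So its degree is two, $\deg\Sigma=n$ and $M^2\geq2n$.

Now $K_S^2=M^2+M\cdot Z+K_S\cdot Z$ gives $0\leq M\cdot Z\leq1$. Since $M\cdot Z=K_S\cdot Z-Z^2$ is even, we get $M\cdot Z=0$ and $Z^2=K_S\cdot Z\geq0$. The Hodge index theorem gives $Z=0$. Finally, the local intersection numbers of two general canonical curves at the base points add up to $K_S^2-2n=j$. This proves the claim.

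Let $\tilde S\to S$ be the blow up of the base scheme and $E$ its exceptional divisor, with $E=0$ if $j=0$. From now on $M$ denotes the pullback to $\tilde S$ of the hyperplane class. Then $K_{\tilde S}\sim M+2E$, $M^2=2n$ and $M\cdot E=j$.

The surface $\Sigma$ has minimal degree, and it is not the Veronese surface since $n\neq4$. By del Pezzo's classification~\cite{EH87}, it is the image of a Hirzebruch surface $\FF=\PP(\mathcal E)$ under the tautological system $|H|$, where
\[
\mathcal E=\OO(n_0)\oplus\OO(n_1),\qquad n_0\geq n_1\geq0,\qquad n_0+n_1=n.
\]
Put $e=n_0-n_1$. If $e<n$, then $\FF\cong\Sigma$. If $e=n$, then $\FF\to\Sigma$ contracts the negative section to the vertex of a cone. Let $\ell$ be a fiber of $\FF\to\PP^1$.

\textbf{Claim 2:} The map $\phi\colon\tilde S\dashrightarrow\FF$ is a morphism. Its composite $f$ with $\FF\to\PP^1$ is a fibration of genus two which contracts $E$ and $\Gamma$.

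Let $F$ be a general member of the pencil, without fixed part, which defines $f$. Then $M\cdot F=2$. The first assertion is clear if $e<n$. If $e=n$, a hyperplane through the vertex gives $M\sim nF+G$ with $G$ effective, so $nF^2\leq2$. Hence $F^2=0$ if $n\geq5$. The same holds if $n=2$, because then $F^2\equiv K_S\cdot F\equiv0\pmod2$. So $f$ is a morphism. Since $\FF$ embeds in $\Sigma\times\PP^1$, so is $\phi$. The field $k(\PP^1)$ is algebraically closed in $k(S)$, for otherwise the quadratic extension $k(S)/k(\FF)$ would come from the base and $S$ would be ruled. Thus $f$ is a fibration.

If $j=1$, put $z=E\cdot F\geq0$. The Gram determinant of $M,F,E$ is $-2nz^2+4z+4$, and it is nonnegative by the Hodge index theorem. As $n\geq5$, we get $z=0$. So $K_{\tilde S}\cdot F=2$ for both values of $j$, and $f$ has genus two.

Suppose that $F\cdot\Gamma_i>0$ for some $i$. Since $M\cdot\Gamma_i=0$, we have $e=n$, and $\phi(\Gamma_i)$ is the negative section. Let $G$ be the pullback of this section. Then $M\sim nF+G$, $G\cdot F=2$ and $G^2=-2n$. The multiplicity of $\Gamma_i$ in $G$ is at most two, so $0=M\cdot\Gamma_i\geq n-4$. Hence $n=2$ and $M=K_S$, and $G$ consists of $(-2)$-curves. Let $G_0\neq0$ be the part of $G$ supported on $\Gamma$. It is disjoint from $G-G_0$, so $G_0\cdot\Gamma_\nu=-2F\cdot\Gamma_\nu$ is even for all $\nu$. The intersection matrix of $\Gamma$ has odd determinant $p$. Therefore $G_0=2A$ for an integral cycle $A$ on $\Gamma$, and
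\[
-4=G^2\leq G_0^2=4A^2\leq-8.
\]
This contradiction proves the claim.

\textbf{Claim 3:} We have $k(S)=k(t,x)(\sqrt\Phi)$, where $\Phi\in k[t,x]$ is an eigenvector of a nonzero diagonal field. Every monomial $t^ix^h$ of $\Phi$ satisfies
\begin{equation}\label{eq-poly}
0\leq h\leq6,\qquad0\leq i\leq w(h):=N+(3-h)e.
\end{equation}
The least $h$ which occurs is at most $1$, and the greatest is at least $5$.

By Lemma~\ref{mult}, $D$ defines an action of $\mu_p$ on $\tilde X$, and $Dt=\tau t\neq0$ for a coordinate $t$ on the base. The morphism $\tilde X\to\PP^{n+1}\times\PP^1$ is equivariant. So $\mu_p$ acts on its image $\FF$, on $\OO(H)$, and on the direct image $\mathcal E$ of $\OO(H)$. Choose a linearization of $\OO(n_0)$. An eigenvector in $\mathrm{Hom}(\OO(n_0),\mathcal E)$ gives an invariant direct summand, and it has an invariant complement because $\mu_p$ is linearly reductive. So we may take the splitting of $\mathcal E$ to be equivariant. Then $D$ is diagonal in the corresponding affine coordinates $t,x$ on $\FF$.

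Let $\tilde X\to W\to\FF$ be the Stein factorization. Then $W\to\FF$ is a double cover with reduced branch curve $B$, and $D$ is regular on $W$. Over the affine chart, $W$ is $y^2=\Phi(t,x)$. The function $Dy=(D\Phi/2\Phi)\,y$ is regular, so $\Phi$ divides $D\Phi$. Since $D$ does not raise degrees, $\Phi$ is an eigenvector.

We have $\phi_*K_{\tilde S}\sim2K_\FF+B$, $\phi_*M\sim2H$, $\phi_*E\sim j\ell$ and $K_\FF\sim-2H+(n-2)\ell$. Hence
\[
B\sim6H+(4+2j-2n)\ell.
\]
Thus $\Phi$ is a section of $\mathrm{Sym}^6\mathcal E\otimes\OO(4+2j-2n)$. The coefficient of $x^h$ has degree at most $(6-h)n_0+hn_1+4+2j-2n=w(h)$. The last assertion of the claim holds because $B$ is reduced.

We can now finish the proof. Let $h_0\leq1$ and $h_2\geq5$ be the extreme exponents of $x$ in $\Phi$. From $w(h_2)\geq0$ we get $e\leq N/2$. By (\ref{eq-poly}), the Newton polygon of $\Phi$ has area at most $12N$ if $h_2=6$, and at most $10N+5e\leq25N/2$ if $h_2=5$. Both numbers are less than $2p$ by (\ref{eq-big}). By Lemma~\ref{trinomial}, $\Phi$ has three terms and its Newton triangle has area $p$.

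Let $h_0\leq h_1\leq h_2$ be the three exponents of $x$. A common divisor of $h_1-h_0$ and $h_2-h_0$ divides $p$, so these two numbers are coprime. In particular $h_0<h_1<h_2$. Suppose that $2\leq h_1\leq4$. Coprimality excludes $(h_0,h_2)=(0,6)$, so $h_2-h_0\leq5$. The area of the triangle is $h_2-h_0$ times its width at height $h_1$. Hence
\[
p\leq5w(h_1)\leq5(N+e)\leq\tfrac{15}2N,
\]
contrary to (\ref{eq-big}).

So $h_1$ is $1$ or $5$. After replacing $x$ by $1/x$ and $y$ by $y/x^3$ if necessary, we have $(h_0,h_1,h_2)=(0,1,d)$ with $d\in\{5,6\}$. The exponents are not collinear, so rescaling $t,x,y$ makes the three coefficients equal to one. After replacing $t$ by $1/t$ if necessary, the equation takes the form (\ref{eq-tri}), with $db-(d-1)a-c=p$. Thus $S$ is the minimal model of one of the surfaces $T$ of Proposition~\ref{compute}. Since $p\geq 47$, we conclude that
\[
K_X^2=K_S^2\geq K_T^2\geq\frac{p-\gamma(p)}5\geq v(p),
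\]
a contradiction.
\end{proof}

Lemma~\ref{cases} and Propositions~\ref{case-5},~\ref{case-1} and~\ref{case-large} prove Theorem~\ref{main-2}(1).

\end{document}
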